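# A Tight (2+ε)-Approximation for Monotone Moldable Job Scheduling with Precedence Constraints

Claude

*Autonomous unpublished manuscript*

**Abstract.** A moldable job can run on any number of $m$ identical machines, and the chosen number determines its processing time. The job is *monotone* if additional machines never reduce its work. We minimize the makespan of $n$ such jobs under arbitrary precedence constraints.

Work on this problem and on its restriction to concave speedups has produced the ratios (1) $5.237$ [Lepère, Trystram, and Woeginger '02], (2) $4.731$ and $3.292$ [Jansen and Zhang '06, '12], and (3) $2.8027$ [Jansen and Ohnesorge '26]. Under a variant of the Unique Games Conjecture, every ratio below $2$ is NP-hard, even if no job can be parallelized [Svensson '11].

We close this gap with a deterministic polynomial-time $(2+\varepsilon)$-approximation for every fixed $\varepsilon>0$. We also show that the standard linear program for the problem has integrality gap $2+O((\log m/m)^{1/3})$. For the contiguous variant we obtain the ratio $4+\varepsilon$.

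## 1 Introduction

A parallel computation usually consists of many jobs that depend on each other, and each job may itself use several machines. A scheduler must then decide when each job runs and how many machines it receives. More machines make a job finish sooner, but they increase its work and leave less room for other jobs.

Formally, we have a set $J$ of $n$ jobs, a strict partial order $\prec$ on $J$, and $m\ge2$ identical machines. For each job $j$ and each $k\in\{1,\dots,m\}$, the input lists a rational processing time $t(j,k)>0$. The corresponding *work* is $w(j,k)=k\,t(j,k)$.

**Assumption 1 (monotony).** $w(j,k)\le w(j,k')$ for every job $j$ and all $k\le k'$.

The usual monotone model also requires $t(j,k)$ to be non-increasing in $k$, which we do not need. Concave speedup functions satisfy Assumption 1 as well [14].

A *schedule* gives each job a start time and a nonempty set of machines. It is *feasible* if:

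- every job occupies its machines without interruption for its processing time;
- jobs that run at the same time use disjoint machine sets;
- whenever $i\prec j$, job $i$ is complete when $j$ starts.

In the *contiguous* variant, every machine set must be an interval. The goal is to minimize the latest completion time, the *makespan*. Its minimum is denoted by $OPT$.

### 1.1 Related Work

For independent monotone jobs, Mounié, Rapine, and Trystram [19] gave a fast $(3/2+\varepsilon)$-approximation, and an approximation scheme is known [10]. Jansen and Ohnesorge [11] lowered the ratio of the fast algorithms to $1.4593+\varepsilon$, also for contiguous schedules. Together with Edler they reached $1.4353+\varepsilon$ [3]. The paper [11] is our starting point. Like it, we bound the total work and move jobs to fewer machines.

Precedence constraints change the picture. For sequential jobs, Graham's list scheduling has ratio $2-1/m$ [8]. Svensson [24] proved that every constant ratio below $2$ is NP-hard, even for unit jobs, assuming the variant of the Unique Games Conjecture introduced by Bansal and Khot [2]. This is the special case $t(j,k)=1$ of our problem.

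For moldable jobs, called *malleable* in older papers, Lepère, Trystram, and Woeginger [15] obtained the ratio $3+\sqrt5$. They combined list scheduling with Skutella's rounding for the time-cost tradeoff problem [23]. Table 1 lists later improvements.

| Ratio | Author (Year) |
|---|---|
| $5.237$ | Lepère, Trystram, Woeginger (2002) [15] |
| $4.731$ | Jansen, Zhang (2006) [13] |
| $3.292$ | Jansen, Zhang (2012) [14] |
| $2.8027$ | Jansen, Ohnesorge (2026) [12] |
| $2+\varepsilon$ | This work |

*Table 1: Ratios for moldable jobs with arbitrary precedence constraints. The speedup assumptions vary; for example, [14] requires concavity. The last row needs only Assumption 1.*

More is known in special cases. Series-parallel orders admit the ratio $(3+\sqrt5)/2+\varepsilon$ [15], and orders of bounded width admit an approximation scheme [9]. For speedups that are linear up to a limit, $(3+\sqrt5)/2$ is achievable even online [5]. Makarychev and Panigrahi [18] obtained $2+\varepsilon$ for power-function speedups in a different model, where a job's share of the machines may change while it runs. For jobs of fixed width, the optimum can exceed both the critical path and the average work by a logarithmic factor [1].

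### 1.2 Our Contribution

We show that moldable jobs can be approximated as well as sequential ones.

**Theorem 1.** *For every fixed $\varepsilon>0$, monotone moldable job scheduling with precedence constraints has a deterministic polynomial-time $(2+\varepsilon)$-approximation. The number of machines is part of the input.*

Under the hypothesis of [24], the constant $2$ is optimal unless P = NP. The same holds for every subclass that contains sequential unit jobs, such as concave speedups.

**Corollary 2.** *For every fixed $\varepsilon>0$, the contiguous variant has a polynomial-time $(4+\varepsilon)$-approximation. For fixed $m$ it has a polynomial-time $(2+\varepsilon)$-approximation.*

The proof rests on two ideas.

1. For many machines, we stretch the time axis of a fractional solution unevenly. The same added time pays for rounding the machine numbers and for fitting the jobs onto the machines.
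2. For few machines, we cut an optimal schedule recursively at the start of a longest job. Each cut is simplified at a cost charged to that job and to the jobs removed at the cut. The errors therefore do not accumulate with the depth of the recursion.

Several tools come from earlier work. The linear program is the standard time-cost relaxation [23, 13, 14]. The stretch is obtained from the logarithmic objective of Eisenberg and Gale [4], which Garg et al. [6] used for preemptive scheduling with precedence constraints. The derandomization follows Raghavan [22].

Splitting time recursively and setting aside job sets without long chains goes back to Levey and Rothvoss [16] and Li [17]. Describing subproblems by the predecessors and successors of a few jobs appears in exact algorithms for unit jobs [20, 21].

The result concerns the approximation ratio. Unlike the algorithm in [11], ours is not meant to be practical: for few machines, the exponent of its running time is polynomial in $1/\varepsilon$.

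### 1.3 Preliminaries

We assume $\varepsilon\le1$. The *length* of job $j$ is $\ell_j=t(j,1)$. For $X\subseteq J$, let $\ell(X)$ be its total length. Its *height* $h(X)$ is the largest total length of a chain in $X$. Assumption 1 gives

$$t(j,k)\le \frac{w(j,k')}{k}\quad\text{for }k\le k'. \tag{1}$$

In particular, $\ell_j\le w(j,k)$ for all $k$, and $\ell(J)/m\le OPT\le\ell(J)$.

Both of our algorithms first reserve machines and half-open time intervals for some of the jobs. They then follow these reservations with a clock that may be *stopped* in order to execute the other jobs. A stop at clock value $c$ takes place before the reservations that begin at $c$. Running jobs continue during a stop. Hence a job is always complete when the clock reaches the end of its interval.

## 2 Description of the Algorithm

The method of [15] has two phases. It first rounds a fractional choice of machine numbers, which increases the critical path and the total work. It then applies list scheduling, which loses again because machines stay idle while a wide job waits. The two losses multiply.

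We postpone the choice of machine numbers until every job has a time window. We start from the following linear program.

$$
\begin{aligned}
\min\ d\quad\text{s.t.}\quad
&\sum_k x_{jk}=1,\qquad \tau_j=\sum_k x_{jk}\,t(j,k),\qquad y_j+\tau_j\le d &&(j\in J),\\
&y_i+\tau_i\le y_j &&(i\prec j),\\
&\sum_{j,k}x_{jk}\,w(j,k)\le md,\qquad x,y\ge0 .
\end{aligned}
$$

Fix an optimal solution. Every schedule gives a feasible solution, so $d\le OPT$. Since $\ell_j\le w(j,k)$, we also have $\ell(J)\le md$.

**Theorem 3.** *Let $R\ge4$ and $M$ be integers with $32R^3\ln m\le M\le m$. In time polynomial in the input size, one can compute a feasible schedule that uses only $M$ machines and has makespan at most*
$$\Bigl(1+\Bigl(1+\frac{13}{R}\Bigr)\frac mM\Bigr)d .$$

The main case is $M=m$, where the bound is $(2+13/R)d$. For large $m$, the largest admissible $R$ gives $\bigl(2+O((\log m/m)^{1/3})\bigr)d$.

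Throughout this section, let
$$\eta=\frac1R,\qquad C=\frac{1-2\eta}{1+\eta}\,M .$$

> **Algorithm 1 (many machines)**
> 1. Solve the linear program.
> 2. Stretch its time axis to obtain a window for each job (Lemma 5).
> 3. Choose a machine number for each job and cut its window into equal slots (Lemma 6).
> 4. Select one slot per job, and reject the jobs that start at an overloaded moment (Lemma 7).
> 5. Run the accepted jobs in their slots. Run each rejected job on a spare machine while the clock is stopped.

### 2.1 Finding the Windows

The endpoints of the intervals $[y_j,y_j+\tau_j)$ cut their convex hull into fewer than $2n$ *segments*. Let $I_j$ be the nonempty set of segments contained in the interval of $j$. The next lemma determines how much time each segment gains.

**Lemma 4.** *Let $a_j\ge\eta/(2n)$ be rational weights with $\sum_ja_j=1$. In polynomial time one can compute a positive probability vector $\nu$ on the segments such that, for every segment $\sigma$,*
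$$\sum_{j:\,\sigma\in I_j}\frac{a_j}{\nu(I_j)}\le1+\eta .$$

With right-hand side $1$, this is the optimality condition for maximizing $\sum_ja_j\ln\nu(I_j)$. Appendix A gives the proof and the algorithm.

**Lemma 5.** *One can compute half-open windows $V_j$ and rates $r_j\ge\eta/(4n)$ with the following properties.*

1. *All windows lie in $[0,T)$, where $T\le\bigl(1+(1+12\eta)m/M\bigr)d$.*
2. *If $i\prec j$, then $V_i$ ends no later than $V_j$ begins.*
3. *At every time, the jobs whose windows contain that time have total rate at most $C$.*
4. *Every job $j$ has a machine number $k$ with $t(j,k)+w(j,k)/r_j\le|V_j|$.*

*Proof.* Put
$$\omega_j=\sum_kx_{jk}w(j,k)+\frac{\eta md}{n},\qquad \Omega=\sum_j\omega_j\le(1+\eta)md,\qquad \Delta=\frac{(1+\eta)\Omega}{C}.$$
Apply Lemma 4 with $a_j=\omega_j/\Omega$. Lengthen every segment $\sigma$ by $\Delta\nu(\sigma)$, shifting the later segments accordingly. Let $V_j$ be the union of the lengthened segments of $I_j$. Property 2 is inherited from the linear program.

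Property 1 holds with $T=d+\Delta$, because $(1+\eta)^3/(1-2\eta)\le1+12\eta$ for $0\le\eta\le1/4$.

Define
$$r_j=\frac{\omega_j}{\Delta\,\nu(I_j)}=\frac{C}{1+\eta}\cdot\frac{a_j}{\nu(I_j)} .$$
Lemma 4 gives Property 3, and $C\ge1$ gives $r_j\ge\eta/(4n)$. Finally,
$$|V_j|=\tau_j+\frac{\omega_j}{r_j}\ \ge\ \sum_kx_{jk}\Bigl(t(j,k)+\frac{w(j,k)}{r_j}\Bigr).$$
The right-hand side is an average over $k$, so some $k$ satisfies Property 4. ∎

The last step is where we avoid the rounding loss. We never need a machine number that preserves time and work separately. We only need to preserve one linear combination of the two, and that is always possible.

### 2.2 Constructing a Schedule

Next we turn the rate $r_j$ into an integer number of machines, used during a part of the window.

**Lemma 6.** *For every job $j$ one can compute positive integers $q_j\le4nR^2$ and $\alpha_j\le m$ such that*

1. *$t(j,\alpha_j)\le|V_j|/q_j$,*
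2. *$\alpha_j/q_j\le(1+\eta)r_j$, and*
3. *$q_j=1$ or $\alpha_j\le2R$.*

*Proof.* Drop the index $j$ from $r,q,\alpha,V$. Take $k$ from Lemma 5(4) and set
$$q=\Bigl\lceil\frac{\min\{k,R\}}{r}\Bigr\rceil,\qquad \alpha=\min\{k,\lceil qr\rceil\}.$$
The bound on $q$ follows from $r\ge\eta/(4n)$.

For (1), suppose first that $\alpha=k$. Since $q\le1+k/r$, we have $q\,t(j,k)\le t(j,k)+w(j,k)/r\le|V|$. Otherwise $qr\le\alpha<k$, and Equation (1) gives $q\,t(j,\alpha)\le w(j,k)/r\le|V|$.

For (2), if $k\le qr$, then $\alpha\le qr$. Otherwise the definition of $q$ forces $R\le qr$. Then $\alpha\le qr+1\le(1+\eta)qr$.

For (3), $q\ge2$ implies $r<R$. Hence $qr<R+r<2R$, and so $\alpha\le2R$. ∎

Cut $V_j$ into $q_j$ half-open *slots* of equal length. On $\alpha_j$ machines, job $j$ fits into any one of them.

Suppose one slot has been selected for each job. Let $L_j$ be the sum of $\alpha_i$ over all jobs $i$, including $j$, whose selected slot contains the start of the selected slot of $j$. We *reject* $j$ if $L_j\ge M$ and *accept* it otherwise.

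**Lemma 7.** *In polynomial time one can select slots such that the rejected jobs have total length at most $d/m$.*

*Proof.* First select the slots independently and uniformly at random. At any fixed time, job $i$ contributes a load $X_i\in\{0,\alpha_i\}$. Its expectation is $\alpha_i/q_i$ inside $V_i$ and zero outside. By Lemmas 5(3) and 6(2), the expected total load is at most $(1+\eta)C=(1-2\eta)M$.

Fix a job $j$, condition on its slot, and consider the loads at the start of that slot. If $q_j=1$, the conditioning changes nothing. Otherwise it raises the expected load by at most $2R\le\eta M$. In both cases
$$\mathbb E[L_j]\le(1-\eta)M .$$

Let $z=1+\eta^2/4$ and $\lambda=\ln z$, so that $\eta^2/8\le\lambda\le\eta^2/4$. Every nonconstant $X_i$ is at most $2R$ and thus satisfies $\lambda X_i\le\eta/2$. From $e^u\le1+u+u^2$ on $[0,1]$ we get
$$\mathbb E\bigl[z^{X_i}\bigr]\le\exp\bigl(\lambda(1+\eta/2)\,\mathbb E[X_i]\bigr).$$
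This also holds for constant $X_i$. By independence,
$$\mathbb E\bigl[z^{L_j-M}\bigr]\le\exp\Bigl(\lambda M\bigl((1+\tfrac\eta2)(1-\eta)-1\bigr)\Bigr)\le\exp\Bigl(-\frac{\eta^3M}{16}\Bigr)\le m^{-2}.$$
The bound holds for every slot of $j$, and therefore without conditioning.

The total length of the rejected jobs is at most
$$\Phi=\sum_j\ell_j\,z^{L_j-M},$$
and $\mathbb E[\Phi]\le\ell(J)/m^2\le d/m$. Now fix the slots one job at a time, always minimizing the conditional expectation of $\Phi$. These expectations can be computed exactly in polynomial time: once the slot of $j$ is given, the expectation of $z^{L_j}$ is a product of $n$ explicit rational numbers. ∎

### 2.3 Repairing the Schedule

*Proof of Theorem 3.* Consider the accepted jobs whose slots contain a given time, and let $j$ be one whose slot starts last. All of them are counted in $L_j\le M-1$. We can therefore reserve machines among the first $M-1$ for the accepted jobs, greedily in the order of their start times.

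Follow these reservations with the clock. When the clock reaches the start of the slot of a rejected job $j$, stop it and run $j$ on machine $M$ for time $\ell_j$.

Every job starts no earlier than the moment the clock enters its window, and it is complete when the clock reaches the end of that window. By Lemma 5(2), the precedence constraints hold. The makespan is at most $T+d/m$. Since $1/m\le\eta$, Lemma 5(1) gives the claimed bound. ∎

The constant $2$ cannot be improved relative to $d$. Let $(m-1)N$ independent jobs precede a chain of $N$ jobs, all with $t(j,k)=1$. Then $d\le N+1$, whereas $OPT\ge(2-1/m)N$.

## 3 Handling Few Machines

Theorem 3 leaves the case in which $m$ is bounded in terms of $\varepsilon$. Here we compare directly with an optimal schedule.

**Theorem 8.** *A schedule of makespan at most $(2+\varepsilon)OPT$ can be computed in time $(nm/\varepsilon)^{O(m^2/\varepsilon^2)}$ times a polynomial in the input size. The same holds for the contiguous variant.*

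Set
$$u=\frac{\varepsilon\,\ell(J)}{2mn},\qquad \delta=\frac{\varepsilon}{4m},\qquad K=\Bigl\lfloor\frac2{\delta^2}\Bigr\rfloor .$$
The *grid* consists of the $O(mn/\varepsilon)$ multiples of $u$ in $[0,\ell(J)+nu]$.

### 3.1 Executing a Plan

A *placement* of job $j$ is a nonempty machine set $P_j$ together with an interval $[s_j,e_j)$ that has grid endpoints and length at least $t(j,|P_j|)$. In the contiguous variant, $P_j$ must be an interval.

A *plan* for a job set in $[a,b]$ treats each job in one of two ways. The job is either *placed* inside $[a,b]$, or *batched* at a grid time $s_j=e_j\in[a,b]$. The plan is *valid* if placed jobs that overlap in time have disjoint machine sets, and $e_i\le s_j$ whenever $i\prec j$.

The jobs batched at the same time form a *batch*. The *cost* of the plan is
$$\frac1m\Bigl(\sum_{j\text{ placed}}w(j,|P_j|)+\sum_{j\text{ batched}}\ell_j\Bigr)+\sum_{\text{batches }B}h(B).$$

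**Lemma 9.** *A valid plan for $J$ in $[0,b]$ yields a feasible schedule whose makespan is at most $b$ plus the cost of the plan.*

*Proof.* Follow the placements with the clock. At the time of a batch $B$, stop the clock until $B$ is complete. By validity, all predecessors of $B$ outside $B$ are already complete. Execute $B$ by list scheduling: whenever a machine is free and a job of $B$ is ready, start that job on that single machine. The resulting schedule is feasible, and it is contiguous if the placements are.

We bound the stops by Graham's argument. Take the job of $B$ that finishes last, then its last-finishing predecessor in $B$, and so on. This gives a chain of length at most $h(B)$. At any moment of the stop when no job of this chain runs, the next one is ready but waiting, so all machines are busy.

Over the whole schedule, all machines can be busy for a time of at most the total work divided by $m$. Hence the stops last at most the cost of the plan in total. ∎

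### 3.2 Computing a Plan

A *simple lower set* is a union of at most $K+m$ sets, each of the form $J$, $\{i:i\preceq x\}$ or $\{i:i\prec x\}$ for a job $x$. *Simple upper sets* are defined with the order reversed.

A *cell* $(U,D,a,b,F)$ of our dynamic program consists of:

- a simple upper set $U$ and a simple lower set $D$, which define the job set $S=U\cap D$;
- grid times $a\le b$;
- a set $F$ of at most $2m$ jobs outside $S$, with valid placements.

A *solution* of the cell is a plan for $S$ in $[a,b]$ that is valid together with the placements of $F$. Its cost counts only the jobs of $S$.

A *split* of the cell chooses a grid time $c\in[a,b]$, a simple lower set $D_1$, and a simple upper set $U_2$. It also chooses a nonempty set $G$ of at most $m$ jobs with placements in $[a,b]$. The sets
$$G,\qquad S_1=U\cap D_1,\qquad S_2=U_2\cap D$$
must be pairwise disjoint subsets of $S$. The remaining jobs of $S$ form a set $B$, which is batched at time $c$.

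Let $F_1$ and $F_2$ consist of the jobs of $F\cup G$ whose intervals meet $[a,c)$ and $[c,b)$, respectively. The *children* of the split are
$$(U,D_1,a,c,F_1)\qquad\text{and}\qquad(U_2,D,c,b,F_2).$$

The *range* of a job is $[a,c]$ if it lies in $S_1$, $[c,c]$ if it lies in $B$, $[c,b]$ if it lies in $S_2$, and $[s_j,e_j]$ if it lies in $F\cup G$. The split is *admissible* if the placements of $F\cup G$ are valid, both children are cells, and every pair $i\prec j$ in $S\cup F$ satisfies at least one of the following:

- **(A1)** both jobs lie in $S_1\cup F_1$, or both lie in $S_2\cup F_2$;
- **(A2)** the range of $i$ ends no later than the range of $j$ begins.

> **Algorithm 2 (few machines)**
> 1. Give every cell with $S=\emptyset$ the value $0$.
> 2. Process the other cells in order of increasing $|S|$. The value of a cell is the minimum, over its admissible splits, of the two children's values plus
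> $$\frac1m\Bigl(\sum_{j\in G}w(j,|P_j|)+\ell(B)\Bigr)+h(B).$$
> It is $\infty$ if there is no admissible split.
> 3. Choose the grid time $b$ that minimizes $b$ plus the value of $(J,J,0,b,\emptyset)$, and execute the corresponding plan.

**Lemma 10.** *For every cell of finite value, the algorithm finds a solution whose cost is at most that value.*

*Proof.* By induction, combine the solutions of the two children with $G$ and $B$. A placed job of $S_1$ can overlap in time only with jobs of $S_1\cup F_1$, and likewise for $S_2$. So there is no machine conflict. A precedence constraint is guaranteed by a child under (A1), and by the ranges under (A2). Batches at the same time merge, which does not increase the cost because $h$ is subadditive. ∎

There are $(n+1)^{O(K+m)}$ simple sets and $2^m(mn/\varepsilon)^{O(1)}$ placements per job. The numbers of cells and splits are therefore within the bound of Theorem 8.

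### 3.3 Bounding the Cost

Take an optimal schedule, and write $i\lhd j$ if $i$ completes no later than $j$ starts. Keep all machine sets and round all processing times up to multiples of $u$. Then start each job as soon as its $\lhd$-predecessors are complete.

This gives valid *reference placements* $[s_j,e_j)$ for all jobs. Every $\lhd$-chain grows by at most $nu$, so they end at a grid time
$$b^*\le OPT+nu\le(1+\varepsilon/2)OPT .$$

The set of jobs that end before a given time need not have a short description. The next lemma obtains one by removing a set of small height. Its proof is in Appendix B.

**Lemma 11.** *Let all jobs of $X\subseteq J$ have length at most $\ell^*>0$. There is a set $B\subseteq X$, closed under taking successors within $X$, such that $X\setminus B$ has at most $K$ maximal elements and*
$$h(B)\le\delta\bigl(\ell(B)+\ell^*\bigr).$$
*The same holds with the order reversed.*

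Call a cell *faithful* if the reference placements satisfy:

- **(F1)** every job of $S$ is placed inside $[a,b]$;
- **(F2)** every $f\in F$ has its reference placement, and $[s_f,e_f)$ contains $a$ or $b$;
- **(F3)** for $f\in F$, if $s_f>a$ then all predecessors of $f$ lie in $D$, and if $e_f<b$ then all successors of $f$ lie in $U$.

The cell $(J,J,0,b^*,\emptyset)$ is faithful.

**Lemma 12.** *Every faithful cell with $S\ne\emptyset$ has an admissible split with faithful children in which $G$ uses its reference placements and*
$$h(B)\le2\delta\,\ell(B\cup G).$$

*Proof.* Let $j^*$ be a job of maximum length in $S$, and put $c=s_{j^*}$. Let $G$ consist of the jobs of $S$ whose reference intervals contain $c$. Then $j^*\in G$ and $|G|\le m$.

*Choosing the sets.* Let $D^0$ be the set of predecessors of all $f\in F\cup G$ with $a<s_f<c$. Let $U^0$ be the set of successors of all $f\in F\cup G$ with $c<e_f<b$.

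By (F2) and the definition of $G$, the interval of every such $f$ contains $c$. So there are at most $m$ of them. By (F3) and $G\subseteq U\cap D$, we have $D^0\subseteq D$ and $U^0\subseteq U$.

Apply Lemma 11 with $\ell^*=\ell_{j^*}$ to
$$X_1=\{j\in S:e_j\le c\}\setminus D^0,$$
and apply its reversed form to
$$X_2=\{j\in S:s_j>c\}\setminus U^0 .$$
Call the resulting sets $B_1$ and $B_2$. Let $D_1$ consist of $D^0$, the maximal elements of $X_1\setminus B_1$, and their predecessors. Define $U_2$ symmetrically from $U^0$ and $X_2\setminus B_2$. Both sets are simple.

We have $D_1\subseteq D$, and every job of $D_1$ ends by time $c$. Moreover $D_1$ avoids $B_1$, since $B_1$ avoids $D^0$ and is closed under successors within $X_1$. With the symmetric facts for $U_2$, this shows
$$S_1=\{j\in S:e_j\le c\}\setminus B_1,\qquad S_2=\{j\in S:s_j>c\}\setminus B_2,\qquad B=B_1\cup B_2 .$$
In particular, $h(B)\le\delta(\ell(B)+2\ell_{j^*})\le2\delta\,\ell(B\cup G)$.

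*The children are faithful.* Property (F1) is immediate. By (F2), the interval of a job in $F_1$ contains $a$ or $c$, and the interval of a job in $F_2$ contains $c$ or $b$. This gives (F2) for the children, and also $|F_1|,|F_2|\le2m$.

For (F3), let $f\in F_1$, so that $s_f<c$. If $s_f>a$, its predecessors lie in $D^0\subseteq D_1$. If $e_f<c$, then $f\in F$ and $e_f<b$, so its successors lie in $U$. The argument for $F_2$ is symmetric.

*The split is admissible.* Let $i\prec j$ be jobs of $S\cup F$.

*Case 1 ($j\in S_1$).* If $i\in S$, then $i\in S_1$ and (A1) holds. If $i\in F$, then $e_i\le s_j<c$. So either $i\in F_1$ and (A1) holds, or $e_i\le a$ and (A2) holds.

*Case 2 ($i\in S_2$).* This is symmetric to Case 1.

*Case 3 ($i\notin S_2$ and $j\notin S_1$).* Unless $i\in F\cup G$, its range ends at $c$. Unless $j\in F\cup G$, its range begins at $c$. Thus (A2) holds if neither job is in $F\cup G$. If both are, it holds because the reference placements are valid.

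Suppose only $j$ lies in $F\cup G$ and (A2) fails. Then $a<e_i\le s_j<c$. Hence $i\in D^0\cap S\subseteq S_1$ and $j\in F_1$, so (A1) holds.

Suppose only $i$ lies in $F\cup G$ and (A2) fails. Then $c<e_i\le s_j<b$. Hence $j\in S_2$ and $i\in F_2$, so again (A1) holds. ∎

*Proof of Theorem 8.* Apply Lemma 12 recursively, starting from $(J,J,0,b^*,\emptyset)$. Every job belongs to $B\cup G$ in exactly one split.

Placed jobs have the same work as in the optimal schedule, and batched jobs have at most that work. The work terms therefore sum to at most $OPT$. The height terms sum to at most
$$2\delta\,\ell(J)\le2\delta m\,OPT=\frac\varepsilon2\,OPT .$$
So $b^*$ plus the value of this cell is at most $(2+\varepsilon)OPT$, and Lemmas 9 and 10 give the schedule. For the contiguous variant, derive the reference placements from an optimal contiguous schedule. ∎

### 3.4 Combining the Two Algorithms

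*Proof of Theorem 1.* Let $R=\lceil13/\varepsilon\rceil$. If $m\ge32R^3\ln m$, apply Theorem 3 with $M=m$. Otherwise $m=O(\varepsilon^{-3}\log(2/\varepsilon))$, and the algorithm of Theorem 8 runs in polynomial time for fixed $\varepsilon$. ∎

*Proof of Corollary 2.* We use Gergov's theorem on dynamic storage allocation [7]. Suppose time intervals have positive integer sizes, and the total size at any time is at most $M$. Then one can, in polynomial time, give each interval a block of that many consecutive addresses in $\{1,\dots,3M\}$ so that overlapping intervals receive disjoint blocks.

Put $R=\lceil80/\varepsilon\rceil$ and $M=\lfloor m/3\rfloor$. If $m$ is sufficiently large in terms of $\varepsilon$, Theorem 3 gives a schedule on $M$ machines with makespan at most $(4+\varepsilon)d$. Gergov's theorem makes it contiguous on $3M\le m$ machines without changing any start time. For bounded $m$, use Theorem 8. ∎

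## 4 Conclusion

Monotone moldable jobs with arbitrary precedence constraints admit a polynomial-time $(2+\varepsilon)$-approximation. This matches the conditional lower bound for sequential unit jobs. For many machines, the ratio already holds against the standard linear program.

### 4.1 Future Work

- *Is the ratio $2+\varepsilon$ possible for contiguous schedules?* Corollary 2 achieves it only for fixed $m$.
- *Is there a practical algorithm with ratio $2$ for every $m$?* A first step would be to decide whether $OPT\le2d$ always holds. Theorem 3 shows this only up to a term that vanishes as $m$ grows.
- *What is the best ratio for fixed $m$?* Svensson's lower bound needs many machines. Algorithm 2 makes no attempt to run batched jobs in the idle periods of the placed jobs.

## A Proof of Lemma 4

Let $\Psi(\nu)=\sum_ja_j\ln\nu(I_j)$, which is always at most $0$. Start with the uniform vector, for which $\Psi\ge-\ln(2n)$. Put $\beta=\eta^2/(16n)$. While some segment $\sigma$ violates the claimed inequality, replace $\nu$ by $(1-\beta)\nu+\beta\mathbf 1_\sigma$.

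Consider one such step. For each job with $\sigma\in I_j$, let
$$v_j=\min\{1/\nu(I_j),\,2/a_j\}.$$
Then $\beta v_j\le\eta/4$. We also have $\sum_{j:\sigma\in I_j}a_jv_j\ge1+\eta$: either one term equals $2$, or the sum is the violated one.

The step multiplies $\nu(I_j)$ by at least $(1-\beta)(1+\beta v_j)$ if $\sigma\in I_j$, and by $1-\beta$ otherwise. We use $\ln(1+s)\ge s(1-s/2)$ for $s\ge0$, and $\ln(1-\beta)\ge-\beta(1+\eta/8)$. The increase of $\Psi$ is then at least
$$\beta\Bigl((1+\eta)\bigl(1-\tfrac\eta8\bigr)-\bigl(1+\tfrac\eta8\bigr)\Bigr)\ge\frac{\beta\eta}{2}.$$

The process therefore ends after $O(nR^3\log(2n))$ steps. Each step adds $O(\log(nR))$ bits to the entries of $\nu$. Since $R\le m$, the running time is polynomial. ∎

## B Proof of Lemma 11

For $j\in X$, let $g(j)$ be the largest total length of a chain in $X$ that starts with $j$. For $z\ge0$, put
$$B(z)=\{j\in X:g(j)\le z\},\qquad \varphi(z)=\ell(B(z)).$$
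The set $B(z)$ is closed under successors within $X$ and has height at most $z$.

Associate with $j$ the interval $[g(j)-\ell_j,\,g(j))$. If $j$ is maximal in $X\setminus B(z)$, then all its successors in $X$ lie in $B(z)$, so its interval contains $z$.

Let $z_0\ge0$ maximize $\delta\varphi(z)-z$. The maximum is attained at $0$ or at one of the values $g(j)$. Comparing $z_0$ with $0$ and with $z_0+2\ell^*$ gives
$$z_0\le\delta\varphi(z_0),\qquad \varphi(z_0+2\ell^*)-\varphi(z_0)\le\frac{2\ell^*}{\delta}.$$

A job whose interval meets $[z_0,z_0+\delta\ell^*]$ satisfies $z_0<g(j)\le z_0+2\ell^*$. These intervals thus have total length at most $2\ell^*/\delta$. By averaging, some $z\in[z_0,z_0+\delta\ell^*]$ lies in at most $2/\delta^2$ of them.

For $B=B(z)$, the set $X\setminus B$ therefore has at most $K$ maximal elements, and
$$h(B)\le z\le\delta\varphi(z_0)+\delta\ell^*\le\delta\bigl(\ell(B)+\ell^*\bigr).$$
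Reversing the order proves the symmetric statement. ∎
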